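# Relaxation time and fractal dimension of eigenstates in the quantum random energy model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Resonant delocalization is used to compute two exponents of the quantum random energy model throughout the energy range in which non-ergodic extended states have been predicted. They govern the time in which a spin configuration decays and the number of configurations over which an eigenstate spreads. The values conjectured from the Rosenzweig–Porter model are shown to be exact in one part of this range and false in the other.

## Introduction

A many-body Hamiltonian can be viewed as a one-particle hopping operator on the graph of its configurations, and much of the thinking on many-body localization rests on this picture [3]. The quantum random energy model (QREM) is the simplest spin glass for which the resulting operator is literally an Anderson model. It is expected to have eigenstates which spread over exponentially many configurations, yet over a vanishing fraction of those with the right energy. The problem addressed here is to determine the size of these states and the time needed to explore them.

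The mechanism is the one which Aizenman and Warzel identified on trees [1,2]. Tunneling amplitudes decay exponentially with distance, while the number of possible partners grows exponentially. When the growth wins, individually unlikely resonances become certain. In the QREM both rates vary with the distance. We show that the shortest distance at which the growth wins fixes both exponents.

The tree argument uses the factorization of the Green function along paths, which is not available here. Two estimates replace it. The first is a formula of Thouless type for tunneling through the non-resonant part of the potential. The second shows that the waves scattered by resonant sites are too incoherent to alter these amplitudes, down to the scale of the level spacing.

## The model

Let $\mathcal Q=\{-1,1\}^N$, with $n=2^N$ sites and Hamming distance $|x-y|$. The QREM [4] is
$$H=\Gamma T+U\quad\text{on }\ell^2(\mathcal Q).$$
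Here $T$ is the adjacency operator, $\Gamma>0$ is the transverse field, and the $U(x)$ are independent centered Gaussians of variance $N$. The spectrum is almost surely simple, because the discriminant is a nonzero polynomial in $U$. Conjugation by $\prod_i x_i$ reverses the sign of $T$, so it suffices to treat energy densities $\epsilon>0$.

Choose $x$ uniformly from the energy shell
$$\mathcal S=\{x:|U(x)-N\epsilon|\le1\},$$
and then a normalized eigenvector $\psi$ with probability $|\psi(x)|^2$. The quantities of interest are the survival probability
$$S_x(t)=|\langle\delta_x,e^{-itH}\delta_x\rangle|^2$$
and the effective number of configurations $|\psi(x)|^{-2}$.

## The expected picture

Put $s(u)=-u\ln u-(1-u)\ln(1-u)$ and $s_\epsilon=s\big(\tfrac12(1-\epsilon/\Gamma)\big)$. Faoro, Feigel'man and Ioffe [8] predicted non-ergodic extended states for
$$0<\epsilon<\Gamma,\qquad \epsilon^2<s_\epsilon. \tag{1}$$
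They kept only tunneling over the distance $N/2$, which leads to a Rosenzweig–Porter model. In our normalization their conjecture reads:

i. The relaxation time is $e^{N\theta_{\rm RP}}$, with $\theta_{\rm RP}=\epsilon^2/2+\ln2-s_\epsilon$.

ii. Eigenstates occupy $e^{ND_{\rm RP}}$ configurations, with $D_{\rm RP}=s_\epsilon-\epsilon^2$.

Resonance counting by Hamming distance, in the forward scattering approximation, appears in [5–7]. A related impurity band model is analyzed in [9], and further heuristic and numerical studies are in [10,11].

On the rigorous side, Manai and Warzel described the eigenvectors near the spectral edge [12] and obtained partial localization results for $\epsilon>\Gamma$ [13]. Partially extended states are understood on the complete graph [14] and in Rosenzweig–Porter models, whose hopping terms are independent random variables [15,16]. These works do not give either exponent in the range (1).

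## Main results

The role of the Lyapunov exponent is played by
$$L(u,\epsilon)=\int_0^u\operatorname{arcosh}_+\frac{|\epsilon|}{2\Gamma\sqrt{v(1-v)}}\,dv,\qquad 0\le u\le\tfrac12,$$
where $\operatorname{arcosh}_+$ vanishes on $[0,1]$. We abbreviate $L(u)=L(u,\epsilon)$. This function increases strictly up to $u_0=\frac12(1-\sqrt{1-\epsilon^2/\Gamma^2})$ and is constant afterwards. Moreover $2L(\frac12)=\ln2-s_\epsilon$, since both sides vanish at $\epsilon=0$ and have derivative $\Gamma^{-1}\operatorname{artanh}(\epsilon/\Gamma)$.

Because $s'(u)=2\operatorname{arcosh}\big(1/(2\sqrt{u(1-u)})\big)$, the function $s-2L$ increases strictly from $0$ to $s_\epsilon$. Under (1) there is thus a unique $u_*\in(0,\frac12)$ with
$$s(u_*)-2L(u_*)=\epsilon^2 .$$
Define
$$\theta=\epsilon^2/2+2L(u_*),\qquad D=\ln2-s(u_*).$$
Both are positive, and $\theta+D=\ln 2-\epsilon^2/2$ is the entropy of the shell.

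**Theorem 1.** *For all $\Gamma$ and $\epsilon$ satisfying (1), the following limits hold in probability as $N\to\infty$.*

*i. For $\tau<\theta<\tau'$,*
$$\inf_{0\le t\le e^{\tau N}}S_x(t)\to1,\qquad e^{-\tau'N}\int_0^{e^{\tau'N}}S_x(t)\,dt\to0 .$$

*ii. $-N^{-1}\ln|\psi(x)|^2\to D$.*

Since $\theta_{\rm RP}-\theta=D-D_{\rm RP}=2L(\frac12)-2L(u_*)$, this decides the conjecture.

**Corollary 1.** *The exponents $\theta_{\rm RP}$ and $D_{\rm RP}$ are correct if and only if $u_*\ge u_0$, that is, $\epsilon^2\ge s(u_0)+s_\epsilon-\ln2$. Otherwise relaxation is exponentially faster, and eigenstates are exponentially larger, than predicted.*

Both cases occur for every $\Gamma$. At the upper end of the range (1), $u_*\to\frac12$. As $\epsilon\to0$, we have $s(u_*)=O(\epsilon^2)$, hence $u_*=o(\epsilon^2)$ and $L(u_*)\le C\epsilon\sqrt{u_*}=o(\epsilon^2)$. Thus $\theta\sim\epsilon^2/2$, whereas $\theta_{\rm RP}\sim(1+\Gamma^{-2})\epsilon^2/2$.

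Although the states are non-ergodic, the spins lose their memory.

**Corollary 2.** *Under (1), the dynamical Edwards–Anderson parameter*
$$\lim_{t_0\to\infty}\frac1{t_0}\int_0^{t_0}\sum_y\frac{x\cdot y}N\,|\langle\delta_y,e^{-itH}\delta_x\rangle|^2\,dt$$
*tends to zero in probability.*

These results come from an estimate on $G(z)=(H-z)^{-1}$, $z=E+i\eta$. Write
$$G(x,x;z)=\frac1{U(x)-\Sigma_x(z)},\qquad \Lambda_x(z)=\frac{\|G(z)\delta_x\|^2}{|G(x,x;z)|^2}.$$
The function $\Sigma_x(z)-z$ is the Borel transform of a measure of mass $\Gamma^2N$ which does not depend on $U(x)$. Hence $\Lambda_x=\operatorname{Im}\Sigma_x/\eta$ is independent of $U(x)$ and decreasing in $\eta$.

**Theorem 2.** *Assume (1). Fix a site $x$ and $\ell_0>0$, and let $E$ be uniform in $[N\epsilon-\ell_0,N\epsilon+\ell_0]$, independently of $U$. For $\eta=e^{-\tau N}$ with $0<\tau\le\infty$,*
$$N^{-1}\ln\Lambda_x(E+i\eta)\to\min\{(\tau-\theta)_+,D\}$$
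*in probability. If $\tau<\theta$, then $\Lambda_x(E+i\eta)\to1$.*

*Proof of Theorem 1, given Theorem 2.* Since $|\mathcal S|/\mathbb E|\mathcal S|\to1$, we may fix $x$ and condition on $x\in\mathcal S$. Then $U(x)$ has a bounded density. Let $\mu_x$ be the spectral measure of $\delta_x$, and $\mu_x^\eta$ its convolution with the Cauchy law of width $\eta\ge0$.

The vector $\varphi=\delta_x+\Gamma T\delta_x/U(x)$ is within $O(N^{-1/2})$ of $\delta_x$. Also, $(H-U(x))\varphi=\Gamma HT\delta_x/U(x)$ has bounded mean square norm. Therefore $E-N\epsilon$ is tight under $\mathbb E\mu_x^\eta$. By the spectral averaging identity $\int\mu_x^\eta(dE)\,dU(x)=dE$ [17], Theorem 2 remains true when $E$ is drawn from $\mu_x^\eta$.

Part ii follows because $|\psi(x)|^2=1/\Lambda_x(E)$ at the eigenvalue $E$ of $\psi$. For part i, Plancherel's theorem gives
$$2\eta\int_0^\infty e^{-2\eta t}S_x(t)\,dt=\int\frac{\mu_x^\eta(dE)}{\Lambda_x(E+i\eta)}=\iint\frac{4\eta^2\,\mu_x(dE)\mu_x(dE')}{4\eta^2+(E-E')^2}. \tag{2}$$
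This tends to $0$ for $\tau>\theta$, which is the second claim. For $\tau<\theta$ it tends to $1$, so $|E-E'|\le\eta$ with $\mu_x\otimes\mu_x$-probability tending to one. Then $S_x(t)\to1$ uniformly for $t\le1/(N\eta)$. ∎

## Proof of Theorem 2: tunneling amplitudes

We write $f\preceq g$ for $f\le e^{o(N)}g$, and $f\simeq g$ if also $g\preceq f$. An event holds *typically* if its probability tends to one.

**1. Separating the resonant sites.** Let
$$\Delta=N^{0.995},\qquad p=\mathbb P(U(x)\ge N\epsilon-\Delta)\simeq e^{-N\epsilon^2/2},\qquad m=np\simeq e^{N(\theta+D)} .$$
Let $B(y)$ and $U^+(y)$ have the law of $U(y)$ conditioned to lie below and above $N\epsilon-\Delta$, respectively. Let $Y$ contain each site with probability $p$. All these choices are independent. We realize $U$ as $B+V$, with $V=(U^+-B)1_Y$, and put
$$H_B=\Gamma T+B,\qquad K(z)=(H_B-z)^{-1}.$$

By a union bound, typically
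$$\max|B|\le2N,\quad\text{and each site has at most $2\sqrt N$ neighbors in } X=\{|B|>N^{3/4}\}. \tag{3}$$
The block of $T$ between spheres of radii $j$ and $j+1$ has norm at most $b_j=\sqrt{(j+1)(N-j)}$. This bound and the sparseness of large values are also the starting point of [12].

**2. The spectrum of the background.**

**Lemma 1.** *There is a deterministic set $\mathcal C$ of at most $N+1$ points, at most $CN^{0.97}$ of them within $4N^{0.97}$ of $N\epsilon$, with the following property. Typically, every eigenvalue of $H_B$ within $\Delta/4$ of $N\epsilon$ is within $r_0=e^{-N^{0.98}}$ of $\mathcal C$.*

*Proof.* Let $|E-N\epsilon|\le\Delta/4$ and $Q=1(\Gamma T>\Delta/2)$. The operators
$$g=(B-E)^{-1},\qquad G'=(B+\Gamma T(1-Q)-E)^{-1}$$
have norm at most $4/\Delta$. Put $\ell=\lceil N^{0.985}\rceil$ and $\phi_y=\sum_{j<\ell}g(-\Gamma Tg)^j\delta_y$. On functions supported in a ball of radius $2\ell$, the norm of $T$ is $O(\sqrt{\ell N})=o(\Delta)$. Consequently
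$$\|(H_B-E)\phi_y-\delta_y\|\le e^{-\ell},\qquad \|Q\phi_y\|\le\|(2\Gamma T/\Delta)^\ell\phi_y\|\le e^{-\ell}. \tag{4}$$
It follows that $\|QG'\delta_y\|\le Ne^{-\ell}$.

We use the matrix Efron–Stein inequality [18]. Let $\mathsf X$ be a bounded Hermitian matrix function of $B$, let $\mathsf X^{(y)}$ arise by resampling $B(y)$, and set $\mathsf V=\frac12\sum_y\mathbb E[(\mathsf X-\mathsf X^{(y)})^2\mid B]$. Then, for integers $j\ge1$,
$$\mathbb E\operatorname{tr}(\mathsf X-\mathbb E\mathsf X)^{2j}\le(4j)^j\,\mathbb E\operatorname{tr}\mathsf V^j .$$

Take $\mathsf X=QG'Q$. Changing $B(y)$ by $b$ changes $\mathsf X$ by a multiple of $(QG'\delta_y)(QG'\delta_y)^{\mathsf T}$, with coefficient at most $|b|+b^2$ in modulus. Hence $\|\mathsf V\|\le C(N+\max|B|)^4N^2e^{-2\ell}$. Choose $j=N$ and apply Markov's inequality on an energy grid of mesh $e^{-\ell}$. As $\mathsf X$ is 1-Lipschitz in $E$, typically $\sup_E\|\mathsf X-\mathbb E\mathsf X\|\le2e^{-\ell/2}$.

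The mean $\mathbb E\mathsf X$ commutes with the symmetries of the cube. On the eigenspace of $\Gamma T$ with eigenvalue $\lambda>\Delta/2$ it is therefore a scalar, $h_\lambda(E)=\mathbb E\langle\chi,G'\chi\rangle$, where $\chi$ is a normalized Walsh function. From $EG'\chi=-\chi+G'B\chi$ we get
$$h_\lambda=-E^{-1}(1+O(\sqrt N/\Delta)),\qquad h_\lambda'=\mathbb E\|G'\chi\|^2\ge h_\lambda^2\ge cN^{-2}.$$

If $E$ is an eigenvalue of $H_B$, then $(\Gamma T)^{-1}+\mathsf X$ is singular on the range of $Q$. So $|\lambda^{-1}+h_\lambda(E)|\le2e^{-\ell/2}$ for some $\lambda$. For each $\lambda$ this defines an interval shorter than $r_0$, within $N^{0.6}$ of $\lambda$. Let $\mathcal C$ contain one point of each nonempty interval. ∎

From now on $B$ is fixed and satisfies (3) and Lemma 1. All estimates are uniform in such $B$. The set
$$I=\{E:|E-N\epsilon|\le\ell_0,\ \operatorname{dist}(E,\mathcal C)\ge N^{-2}\}$$
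fills the energy window up to measure $O(1/N)$. For $E\in I$, Lemma 1 and (4) give
$$\|K(E)\|\le2N^2,\qquad \|(B(y)-E)K(E)\delta_y-\delta_y\|\le N^{-0.4}. \tag{5}$$

**3. An upper bound of Agmon type.**

**Lemma 2.** *If $|z|\le CN$, $\min|B-z|\ge N^{0.85}$ and $d\le N/2$, then*
$$\|1_{\{|\cdot-x|\ge d\}}K(z)\delta_x\|\le\|K(z)\|\,e^{-NL(d/N,\operatorname{Re}z/N)+O(N^{0.95})}.$$

*Proof.* By duality it suffices to bound $|f(x)|/\|f\|$ when $(H_B-z)f=0$ on $\{|\cdot-x|<d\}$. On that set $|B-z||f|\le\Gamma T|f|$.

Let $E'=|\operatorname{Re}z|-N^{0.9}$, and let $r$ be the smaller of $d$ and the first $j$ with $2\Gamma b_j\ge E'$. Define $\lambda_j\geq0$ by $2\Gamma b_j\cosh\lambda_j=E'$ for $N^{0.9}\le j<r$, and $\lambda_j=0$ otherwise. Since $\operatorname{arcosh}_+$ is Hölder continuous of order $\frac12$,
$$\textstyle\sum_j\lambda_j=NL(d/N,\operatorname{Re}z/N)+O(N^{0.95}).$$
If the sum vanishes there is nothing to prove.

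Otherwise let $\tilde f=|f|\exp\sum_{i\ge j}\lambda_i$ on the sphere of radius $j<r$, and $\tilde f=0$ elsewhere. Multiply the inequality for $|f|$ by $\tilde f^2/|f|$ and sum:
$$\langle\tilde f,|B-z|\tilde f\rangle\le\Gamma\langle\tilde f,\tilde T\tilde f\rangle+CN^2\|f\|^2 .$$
Here $\tilde T$ is the adjacency operator of the ball with edge weights $\cosh\lambda_j\le CN^{0.05}$. By construction $\Gamma\|\tilde T\|\le E'$. By (3) and the Schur test, $\|\tilde T1_X\|\le CN^{0.8}$. Therefore
$$\Gamma\langle\tilde f,\tilde T\tilde f\rangle\le E'\|1_{X^c}\tilde f\|^2+CN^{0.8}\|\tilde f\|^2 .$$
Since $|B-z|\ge E'1_{X^c}+N^{0.85}$, we obtain $\tilde f(x)\le\|\tilde f\|\le N\|f\|$. ∎

**4. A matching lower bound.** For $d\le N/2$ put $k=\binom Nd$ and
$$\xi(z)=k^{-1/2}e^{-NL(d/N,\operatorname{Re}z/N)},\qquad\xi=\xi(N\epsilon).$$
As in the Thouless formula and Herman's subharmonicity argument, the behavior of $K$ at $z=\infty$ forces Lemma 2 to be sharp.

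**Lemma 3.** *For each $x$, all but a fraction $2/N$ of the sites $y$ with $|x-y|=d$ satisfy*
$$\big|\{E\in I:|K(x,y;E)|\le\xi e^{-N^{0.995}}\}\big|<1/N .$$

*Proof.* Write $f(z)=K(x,y;z)$. Let $C_0=\Gamma+3$, and let $\mathcal M$ denote the mean in $\varphi$ over the ellipse $z=C_0N\cos(\varphi-iN^{-0.1})$. This ellipse encloses the spectrum of $H_B$ and the values of $B$ at distance at least $cN^{0.9}$. As $f(z)\sim-d!\,\Gamma^dz^{-d-1}$ at infinity, subharmonicity gives
$$\mathcal M\ln|f|\ge\ln\big[d!\,(2\Gamma/(C_0N))^d\big]-CN^{0.9}.$$
For $a\ge1$ the mean of $\operatorname{arcosh}_+(a|\cos\varphi|)$ is $\ln a$, as one sees by comparing the Green functions of $[-1,1]$ and $[-a,a]$ at infinity. By Stirling's formula, $\mathcal M\ln\xi(z)$ equals the logarithm on the right up to $O(N^{0.9})$. Thus
$$\mathcal M\ln|f/\xi(z)|\ge-CN^{0.9}. \tag{6}$$

Let $\mathbb D$ be a disc about $N\epsilon$, of radius between $3N^{0.97}$ and $4N^{0.97}$, whose boundary stays $N^{-2}$ away from $\mathcal C$. Remove the discs of radius $3r_0$ about $\mathcal C$ to obtain $\mathbb D'$. On the $r_0$-neighborhood of $\mathbb D'$ we have $\|K\|\le1/r_0$ and $\xi(z)=\xi e^{O(N^{0.985})}$.

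Integrate the square of Lemma 2 over this neighborhood and, after division by $\xi(z)^2$, over the ellipse. Markov's inequality and the mean value property show that all but a fraction $2/N$ of the $y$ satisfy
$$\sup_{\mathbb D'}|f|\le\xi e^{N^{0.99}},\qquad\mathcal M\ln_+|f/\xi(z)|\le CN^{0.95}.$$

Suppose that for such a $y$ the set $\mathcal Z$ in the statement has measure at least $1/N$. With $g_{\mathbb D}$ the Green function of $\mathbb D$, put
$$h(z)=\frac{c}{|\mathcal Z|\ln N}\int_{\mathcal Z}g_{\mathbb D}(z,E)\,dE-2N^{-0.98}\sum_{e\in\mathcal C\cap\mathbb D}g_{\mathbb D}(z,e).$$
For small $c$ we have $h\le1$ everywhere and $h\le0$ on $\partial\mathbb D'$. The maximum principle on $\mathbb D'\setminus\mathcal Z$ yields
$$\ln|f/\xi|\le N^{0.99}-N^{0.995}h .$$
Where the ellipse has $|\operatorname{Re}z-N\epsilon|\le N^{0.97}$, we have $h\ge c'/\ln N-CN^{-0.01}\ln N$. This part has $\varphi$-measure at least $c'N^{-0.03}$. Hence $\mathcal M\ln|f/\xi(z)|\le-N^{0.96}$, which contradicts (6). ∎

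## Proof of Theorem 2: resonances

**5. Reduction to the sites of $Y$.** Fix $E\in I$ and write $K=K(E)$. Expectations now refer to $(Y,U^+)$. For $y\in Y$ let $\omega_y=1/V(y)$, and define
$$R=R_\eta=(\omega+K-i\eta)^{-1}\ \text{ on }\ell^2(Y),$$
extended by zero to $\ell^2(\mathcal Q)$. Put
$$A=1-RK,\qquad\mathcal G=KA,\qquad v_x=\sqrt\eta\,A\delta_x,\qquad\sigma_x=\|v_x\|^2 .$$

To compare these with the true resolvent, let $\mathcal R=(\omega+K(z))^{-1}$ on $\ell^2(Y)$. Then $G(z)=K(z)(1-\mathcal RK(z))$ and $G(z)V=K(z)\mathcal R$. For $\eta\le1$ we have $\operatorname{Im}K(z)\ge c\eta N^{-2}$ and $\|K(z)-K\|\preceq\eta$. The resolvent identity therefore gives
$$\|Rf\|\simeq\|\mathcal Rf\|\simeq\|G(z)Vf\|,\qquad\|G(z)\delta_x\|^2\simeq\sigma_x/\eta\quad(x\notin Y). \tag{7}$$

A superscript $y$ means that $y$ has been removed from $Y$. For $y\in Y$ the Schur complement formula reads
$$R=R^y+R(y,y)(A^y\delta_y)(A^y\delta_y)^{\mathsf T},\qquad R(y,y)^{-1}=\omega_y+\operatorname{Re}\mathcal G^y(y,y)-i\sigma_y^y . \tag{8}$$

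Let $\varrho_y$ be the density of $\omega_y$ on the event $y\in Y$. It has mass $p$ and is bounded by $CN^2p$. By (5),
$$\varrho_y\succeq p\quad\text{on }I_y=-K(y,y)+[-N^{-2},N^{-2}], \tag{9}$$
because $U(y)=N\epsilon+O(N^{0.6})$ there.

Put $q=N^4p$, and assume throughout that $\eta\ge4^{-N}$. Integrating (8) over $\omega_y$ shows that, for every nonnegative function $\Phi$ of the configuration,
$$\mathbb E\big[|R(y,y)|\,\Phi^y\big]\le q\,\mathbb E\Phi . \tag{10}$$

This gives a counting bound, by an argument in the manner of [19]. For deterministic $\Omega\subset\mathcal Q$ let $Z=\eta\sum_{y\in\Omega}\operatorname{Im}R(y,y)$. By (8), $|Z-Z^y|\le1$. So (10) gives $\mathbb EZe^{tZ}\le e^tq\eta|\Omega|\,\mathbb Ee^{tZ}$ for $t\geq0$. Integrating over $0\le t\le1$ yields
$$\mathbb P\big(Z\ge2q\eta|\Omega|+N^2\big)\le e^{-N^2}. \tag{11}$$

Let $\mathcal B=Y\cup\{y:|(KRK)(y,y)|>N^{-3}\}$. Then $|\mathcal B|\preceq|Y|+\operatorname{tr}|R|$, and $\operatorname{tr}|R_\eta|$ is bounded by a constant times $|Y|+\sum_{2^j\eta\le1}\operatorname{tr}\operatorname{Im}R_{2^j\eta}$, the sum being over $j\geq0$. Hence, for $\eta\ge1/m$,
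$$|\mathcal B|\preceq np\quad\text{outside an event of probability }e^{-N^2/2}. \tag{12}$$

**6. The upper bound on the level width.** Fix a small $\beta>0$. Write $K=K_0+K_1$, where $K_0$ keeps the entries with $|x-y|\le(u_*-\beta)N$. Set
$$\gamma=e^{-N\theta},\qquad\gamma_1=p\,e^{-2NL(u_*-\beta)},\qquad d=\lceil(u_*+\beta)N\rceil,$$
with $k$ and $\xi$ as in step 4. Lemma 2 and the monotonicity of $s-2L$ give, for some $c_\beta>0$,
$$\kappa:=q\max_x\|K_0\delta_x\|_1\le e^{-c_\beta N},\qquad p\max_x\|K_1\delta_x\|^2\preceq\gamma_1,\qquad pk\xi\ge e^{c_\beta N}. \tag{13}$$
Each of $\gamma_1$, $\xi$ and $1/(pk)$ equals $\gamma e^{O(\beta N)}$, and $\gamma\preceq\gamma_1$.

Let $[\,\cdot\,]$ denote expectation combined with uniform averages over the sites $x,y$ that appear. Define the far field $a_x=\sqrt\eta\,RK_1\delta_x$. We claim that, outside a set of $E\in I$ of measure $o(1)$,
$$[\|a_x\|^2]\preceq\gamma_1\quad\text{for all }\eta\ge4^{-N}. \tag{14}$$

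For $\eta\ge1$ this follows from $\|R\|\le1/\eta$. For $\eta\le1$, consider one of the at most $N+2$ components of $I$. Write $f(E)=K_1(E)\delta_x$ as its value at an endpoint plus the integral of $f'$. Lemma 2 and Cauchy's estimate give $p(\|f\|^2+\|f'\|^2)\preceq\gamma_1$. For each fixed vector $f_0$,
$$\mathbb E\int\eta\|G(E+i\eta)Vf_0\|^2dE=\pi\,\mathbb E\|Vf_0\|^2\preceq p\|f_0\|^2 .$$
By (7) and Minkowski's inequality, (14) holds after integration over $I$. Markov's inequality for the $O(N)$ dyadic values of $\eta$, and the monotonicity of $\|R_\eta f\|$, prove the claim.

We discard a further set of energies of measure $o(1)$, so that by Lemma 3 all but $o(1)$ of the pairs at distance $d$ have $|K(x,y)|\succeq\xi$. We fix one of the remaining energies.

By (8),
$$v_x=\sqrt\eta\,\delta_x-a_x-\sum_yK_0(x,y)R(y,y)v_y^y. \tag{15}$$
By (10), the last term has mean norm at most $\kappa[\|v_x\|]$. Therefore
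$$[\|v_x\|]\preceq\sqrt\eta+\sqrt{\gamma_1},\qquad[\|RK\delta_x\|]\preceq\kappa+\sqrt{\gamma_1/\eta}. \tag{16}$$

**7. Incoherence of the scattered waves.** In steps 7–9, fix $\theta<\tau<\theta+D$ and $0<\nu<\min\{\theta+D-\tau,\epsilon^2/2\}$. Let $\eta_j=2^je^{-\tau N}$ for $0\le j\le J$, where $\eta_J$ is the first term above $e^{\nu N/2}$. Put $W_\eta=K_1R_\eta K_1$.

**Lemma 4.** *For each $\eta=\eta_j$, $\ [|W_\eta(x,y)|]\preceq e^{-\nu N/8}\gamma_1$.*

*Proof.* Let $F=K_1A$. By (8), $(K_1R)(x,y)=R(y,y)F^y(x,y)$. With absolute values taken entrywise, (10) and (13) give
$$F=K_1-W-K_1RK_0,\qquad[|K_1RK_0|]\le\kappa[|F|],\qquad[|K_1|]\preceq\sqrt{\gamma_1/m}\preceq e^{-\nu N/2}\gamma_1. \tag{17}$$
Telescoping with $R_\eta-R_{2\eta}=-i\eta R_\eta R_{2\eta}$ yields
$$|W_\eta(x,y)|\le\sum_{j<J}|a_x(\eta_j)^{\mathsf T}a_y(\eta_{j+1})|+|W_{\eta_J}(x,y)|. \tag{18}$$
The last term has expectation $\preceq e^{-\nu N/2}\gamma_1$ for every pair. The sum is at most $\alpha_x\alpha_y$, where $\alpha_x=\sum_j\|a_x(\eta_j)\|$ satisfies $[\alpha_x^2]\preceq\gamma_1$. In particular $[|F|]\preceq\gamma_1$ at every scale.

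Next we bound a mixed moment. By (8), $a_x=a_x^y+R(y,y)F^y(x,y)v_y^y$ and $|R(y,y)|^2\sigma_y^y\le|R(y,y)|$. Hence (10) gives
$$\mathbb E\big[\alpha_x|R(y,y)|\,\|v_y^y\|\big]\le q\,\mathbb E\big[\alpha_x\|v_y\|\big]+q\sum_j\mathbb E|F_{\eta_j}(x,y)| .$$
Combining this with (15) and absorbing the term with the factor $\kappa$, we find
$$[\alpha_x\|v_y\|]\preceq\lambda\gamma_1,\qquad\lambda:=\sqrt{1+\eta/\gamma_1}. \tag{19}$$

Now use the identity $\sum_y|R(y,y)|^2|F^y(x,y)|^2=\|a_x\|^2/\eta$. If $|(KR^yK)(y,y)|\le N^{-3}$, then (8) and (9) give
$$\int\varrho_y|R(y,y)|^2d\omega_y\succeq \frac p{(1+\eta)\sigma_y^y}.$$
Consequently
$$\big[1_{y\notin\mathcal B}|F(x,y)|^2/\sigma_y\big]\preceq\frac{(1+\eta)\gamma_1}{m\eta}.$$

Let $\mathcal A$ be the event that $y\notin\mathcal B$ and $\|v_y\|\le e^{\nu N/8}\lambda\alpha_y$. Since $(1+\eta)\lambda^2/(m\eta)\preceq e^{-\nu N/2}$, Cauchy–Schwarz gives $[1_{\mathcal A}|F|]\preceq e^{-\nu N/8}\gamma_1$. On the complement, (19), (12) and Cauchy–Schwarz in the site averages give
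$$[1_{\mathcal A^c}\alpha_x\alpha_y]\preceq(e^{-\nu N/8}+\sqrt p)\,\gamma_1 .$$
Use (17) and (18) on $\mathcal A^c$ and absorb $\kappa[|F|]$. This yields $[|F|]\preceq e^{-\nu N/8}\gamma_1$, and (17) transfers the bound to $W$. ∎

**8. The amplitudes survive.** Lemma 4 concerns uniformly chosen pairs, whose distance is about $N/2$. Positivity lets us carry it to the distance $d$. Let $P(x,y)=k^{-1}1_{|x-y|=d}$, and write $(X_1,X_2)=n^{-1}\sum_{x,y}X_1(x,y)X_2(x,y)$.

**Lemma 5.** *If $\beta$ is small enough, then at $\eta=\eta_0$*
$$(P,\mathbb E|\mathcal G-K|)\preceq e^{-c_\beta N}\xi,\qquad(P^2,\mathbb E|\mathcal G|)\preceq1/(pk).$$

*Proof.* Put $\mathsf K=q|K_0|$, $\mathsf D=(1-\mathsf K)^{-1}$ and $\mathsf w=\mathbb E|W|$. By (8) and (10), entrywise,
$$\mathbb E|F-K_1|\le\mathsf w+(\mathbb E|F|)\,\mathsf K,\qquad\mathbb E|\mathcal G-K|\le\mathbb E|F-K_1|+\mathsf K\,\mathbb E|\mathcal G| .$$
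Solving these inequalities gives
$$\mathbb E|\mathcal G-K|\le\mathsf D\mathsf w\mathsf D+(\mathsf D|K|\mathsf D-|K|). \tag{20}$$

Let $\mathsf N_\rho$ be the Markov kernel which flips each spin independently with probability $(1-\rho)/2$. For $\rho=1-2d/N$ it is positive definite, and $P\le(N+1)\mathsf N_\rho$ entrywise. Choose an integer $r$, independent of $\beta$, with $(1-2u_*)^r\le\nu/16$. The entries of $\mathsf N_\rho^r=\mathsf N_{\rho^r}$ are then at most $e^{\nu N/16}/n$.

At any scale $\eta_j$, regard $\Phi_x=a_xa_x^*/\|a_x\|$ (zero if $a_x=0$) as a vector for the inner product $\mathbb E\operatorname{tr}$. Since $\langle a_x,a_y\rangle=\operatorname{Im}W(x,y)$,
$$0\le\langle\Phi_x,\Phi_y\rangle\le\mathbb E|W(x,y)| .$$
The field $\Psi=\mathsf D\Phi$ also has nonnegative inner products. Use the normalized counting measure on $\mathcal Q$. Then (14) gives $\|\Psi\|^2\preceq\gamma_1$, and Lemma 4 gives $\langle\Psi,\mathsf N_\rho^r\Psi\rangle\preceq e^{-\nu N/16}\gamma_1$. By the spectral theorem and Hölder's inequality,
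$$\langle\Psi,\mathsf N_\rho^2\Psi\rangle\le\langle\Psi,\mathsf N_\rho\Psi\rangle\preceq e^{-\nu N/(16r)}\gamma_1 .$$

For consecutive scales, distinguished by a prime,
$$\mathbb E|a_x^{\mathsf T}a_y'|\le\langle\bar\Phi_x,\Phi_y'\rangle^{1/2}\big(\mathbb E\|a_x\|\|a'_y\|\big)^{1/2}.$$
Sum this against $\mathsf D\mathsf N_\rho\mathsf D$ or $\mathsf D\mathsf N_\rho^2\mathsf D$. Apply Cauchy–Schwarz, first to the sum and then to the positive definite form. By (18),
$$(P+P^2,\mathsf D\mathsf w\mathsf D)\preceq e^{-c_0N}\gamma_1,$$
with $c_0>0$ independent of $\beta$. For small $\beta$ this is $\preceq1/(pk)\le e^{-c_\beta N}\xi$.

For the second term of (20), split $K$ at the distance $d$. By Lemma 2, the rows of the inner part have $\ell^1$-norm $\preceq k\xi$, and those of the outer part have $\ell^2$-norm $\preceq\sqrt k\,\xi$. The entries of $P$ are at most $1/k$, and its rows have norm $k^{-1/2}$. As $\mathsf D-1$ has norm at most $2\kappa$ on both $\ell^1$ and $\ell^2$,
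$$(P,\mathsf D|K|\mathsf D-|K|)\preceq\kappa\xi .$$
This proves the first claim.

Finally, $k\|P^2\delta_x\|^2$ is the probability that three steps of $P$ end at distance $d$. Under $\mathsf N_{\rho^3}$ the mean distance is $d+N(\rho-\rho^3)/2$. By Hoeffding's inequality the probability is $\preceq e^{-2c_1N}$, with $c_1>0$ independent of small $\beta$. Splitting $K=K_0+K_1$, we obtain
$$(P^2,\mathsf D|K|\mathsf D)\preceq\frac1{pk}+e^{-c_1N}\sqrt{\frac{\gamma_1}{pk}}\preceq\frac1{pk}.\qquad∎$$

**9. Resonances are certain.** We now follow the second moment argument of [2], at $\eta=\eta_0$. Let $w=\sqrt{\xi/(pk)}$. By (13), $w$ is exponentially larger than the level spacing $1/(pk)$ on a sphere, and exponentially smaller than the amplitude $\xi$. Define
$$z_y=\operatorname{Im}\frac1{R(y,y)^{-1}-iw},\qquad\mathcal N_x=\frac1\pi\sum_yP(x,y)\,\frac{1(y\in Y,\ \omega_y\in I_y)}{\varrho_y(\omega_y)}\,z_y .$$
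Note that $0\le z_y\le1/w$ and $\int_{\mathbb R}z_y\,d\omega_y=\pi$.

*i. The second moment.* For distinct $y,y'\in Y$ we can write $R(y,y)^{-1}=a-g^2/b$ and $R(y',y')^{-1}=b-g^2/a$. Here $g=\mathcal G^{yy'}(y,y')$, and $a,b$ are translates of $\omega_y,\omega_{y'}$ into the lower half-plane. We claim that
$$\iint z_yz_{y'}\,d\omega_y\,d\omega_{y'}\le\pi^2+C|g|/w. \tag{21}$$

The region $|b|\le2|g|$ contributes at most $4\pi|g|/w$, and so does $|a|\le2|g|$. Elsewhere $|g^2/a|$ and $|g^2/b|$ are at most $|g|/2$. There, if $|g|\le w$,
$$z_y\le(1+C|g|/w)\operatorname{Im}(a-iw)^{-1}.$$
If $|g|>w$, then $z_y\le C(|\operatorname{Im}a|+|g|)/|a|^2$, whose integral over $|a|\ge2|g|$ is bounded. The same bounds hold for $z_{y'}$, and (21) follows.

The diagonal terms are bounded by (9). Since $\mathbb E|g|\le2\,\mathbb E|\mathcal G(y,y')|$, Lemma 5 gives
$$[\mathcal N_x^2]\le1+\frac{e^{o(N)}}{pkw}=1+o(1).$$

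*ii. The first moment.* Suppose that typically $\sigma_x\ge\zeta$, for uniform $x$. Let $\gamma_2=e^{\beta N}\gamma_1$. For a uniform pair at distance $d$, Lemma 5, (12) and (16) show that typically
$$|\mathcal G^y(x,y)|\succeq\xi,\qquad\zeta\le\sigma_y^y\le\gamma_2,\qquad|(KR^yK)(y,y)|\le N^{-3}.$$
Condition on such a configuration, and write $\sigma=\sigma_y^y$ and $w'=\sigma+w$.

As a function of $\omega_y$, the quantity $z_y/\pi$ is a Cauchy density of width $w'$. The window of radius $Nw'$ about its center lies in $I_y$ and has mass $1-o(1)$. In this window $|R(y,y)|\ge1/(2Nw')$. By (8),
$$v_x=v_x^y-R(y,y)\,\mathcal G^y(x,y)\,v_y^y .$$
Two values of $\omega_y$ in the window at distance $h$ therefore give vectors $v_x$ at distance at least $h(2Nw')^{-2}|\mathcal G^y(x,y)|\sqrt\sigma$. Hence the part of the window where
$$\|v_x\|\le N^{-3}|\mathcal G^y(x,y)|\sqrt\sigma/w'$$
has diameter at most $8w'/N$, and mass $o(1)$. On the rest of the window $\sigma_x\ge\zeta'$, for a deterministic
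$$\zeta'\simeq\min\{\zeta\xi^2/w^2,\ \xi^2/\gamma_2\}.$$
It follows that $[\mathcal N_x1(\sigma_x\ge\zeta')]\ge1-o(1)$.

*iii. Iteration.* By Cauchy–Schwarz, parts i and ii show that typically $\sigma_x\ge\zeta'$. We may start with $\zeta=\eta$, because $\sigma_x\ge\eta$ for $x\notin Y$. Since $\xi^2/w^2=pk\xi\ge e^{c_\beta N}$, a number of iterations independent of $N$ gives, typically,
$$\sigma_x\succeq\xi^2/\gamma_2\ge e^{-C\beta N}\gamma. \tag{22}$$

**10. Conclusion.** Typically $|G(x,x;z)|\simeq1$. Indeed, $|U(x)-\Sigma_x|\ge1$ typically, because $U(x)$ has density $O(N^{-1/2})$. Also, the weak $L^1$ bound for Borel transforms gives $|\Sigma_x(z)-z|\le N^2$ outside an energy set of measure $O(1/N)$. Thus $\Lambda_x\simeq\sigma_x/\eta$ by (7). After averaging over $B$, symmetry lets us replace a uniform $x$ by a fixed one.

For $\theta<\tau<\theta+D$, the claim follows from (16) and (22), as $\beta$ is arbitrarily small.

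For $\tau<\theta$ and small $\beta$, (16) shows that $RK\delta_x$ is typically exponentially small. So is $\mathcal RK(z)\delta_x$, by (7) and the bound $\mathbb E\|1_Y(K(z)-K)\delta_x\|^2\preceq p\eta^2$. Then $G(z)\delta_x-K\delta_x$ is exponentially small, and (5) gives $\Lambda_x\to1$.

For the upper bound at $\tau=\infty$, take $\eta=e^{-\beta N}/m$. By (10), $\mathbb E\operatorname{tr}\operatorname{Im}R\le qn$. So typically $\omega+K$ has no eigenvalue in $[-\eta,\eta]$, and then $\|(\omega+K)^{-1}f\|\le2\|Rf\|$. By (16), typically
$$\Lambda_x(E)\preceq1+\gamma_1/\eta\le e^{N(D+C\beta)}.$$
Monotonicity of $\Lambda_x$ in $\eta$ supplies the remaining cases. ∎

## Proof of Corollary 2

The time average equals $\sum_\psi|\psi(x)|^2\,x\cdot M_\psi/N$, where $M_\psi=\sum_y|\psi(y)|^2y\in[-1,1]^N$. Fix $c>0$. Rounding $M_\psi$ to a grid shows that $\{x:|x\cdot M_\psi|>2cN\}$ lies in one of $e^{O(N)}$ deterministic sets, each of size at most $2ne^{-c^2N/2}$. Call this set $\Omega_\psi$. It suffices to show that $\mathbb P(x\in\Omega_\psi)\to0$.

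Let $\eta=e^{\nu N}\gamma$ with $\nu>0$ small, and let $E_\psi$ be the eigenvalue of $\psi$. By Theorem 1 and its proof,
$$E_\psi\in I,\qquad|\psi(x)|^2\le e^{-N(D-\nu)},\qquad\mu_x([E_\psi-\eta,E_\psi+\eta])\ge\tfrac12,$$
outside an event whose probability vanishes as $N\to\infty$ and then $\ell_0\to\infty$.

Let $E$ be the point nearest to $E_\psi$ in an $\eta$-net of $I$. Sites of $\mathcal S$ lie in $Y$ and have $V(x)\ge1$. The last condition and (7) therefore give $\eta\operatorname{Im}R(x,x)=\eta^2\|R\delta_x\|^2\succeq1$ at the energy $E$.

Apply (11) to all sets and all points of the net. For each $\psi$, the number of such $x\in\Omega_\psi$ is then $\preceq1+e^{N(D+\nu-c^2/2)}$. Since $H-H_B$ has rank $|Y|$, there are at most $(N+2)|Y|\preceq|\mathcal S|$ eigenvalues in $I$. The remaining probability is thus
$$\preceq e^{-N(D-\nu)}+e^{N(2\nu-c^2/2)},$$
which vanishes for small $\nu$. ∎

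## Discussion

The two cases of Corollary 1 have a simple origin. The golden rule assigns to the sphere of radius $uN$ the decay rate $e^{-N(\epsilon^2/2+2L(u))}$, but only spheres with $u>u_*$ contain enough levels to absorb the state. If $u_*\ge u_0$, all these spheres up to $u=\frac12$ give the same exponent, and it is harmless to keep only the distance $N/2$. If $u_*<u_0$, the nearest resonances dominate. In both cases $e^{ND}$ is, to exponential order, the number of balls of radius $u_*N$ needed to cover the cube.

Theorem 1 determines the typical weight $|\psi(x)|^2$, and thus the information dimension $D/\ln2$. It does not determine the higher moments of $|\psi|^2$, which may be governed by rare sites. It also concerns only the eigenstates seen from the classical energy shell. The transversally polarized states in the narrow bands of Lemma 1, and the band center $\epsilon=0$, lie outside its scope.

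Steps 7–9 use independence of the potential, but little geometry beyond the mixing of the spin-flip kernel. It is an open question whether they extend to correlated landscapes such as the quantum $p$-spin models.
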